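\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\E}{\mathcal E}
\newcommand{\bu}{\mathbf u}
\newcommand{\bw}{\mathbf w}
\newcommand{\eps}{\varepsilon}
\newcommand{\parag}[1]{\vspace{2mm}\noindent{\bf #1} }

\begin{document}
\title{Distinct distances on curved surfaces\\ and in normed planes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that $n$ points on a smooth compact Riemannian surface determine $\Omega(n^{1-\eps})$ distinct geodesic distances, provided that the ratio between the largest and the smallest distance is at most polynomial in $n$. The same holds for every smooth Finsler metric, and in particular for every smooth planar norm whose unit circle has nonvanishing curvature. The exponent is sharp.
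\end{abstract}

\section{Introduction}
Erd\H os \cite{Erd} asked in 1946 for the least number of distances spanned by $n$ points in the plane. A square grid spans $O(n/\sqrt{\log n})$, and Guth and Katz \cite{GK} proved the lower bound $\Omega(n/\log n)$. Their proof studies lines in the three-dimensional group of rigid motions. Such a group is also available on the sphere and the hyperbolic plane \cite{RS}, and in $\CC^2$, where Sheffer and Zahl \cite{SZ} obtained the bound $\Omega(n^{1-\eps})$. The recent solutions of the problem in higher dimensions \cite{TYZ,OA1} and of the weak pinned problem \cite{OA2} also concern the Euclidean metric.

A general metric has neither rotations nor algebraic circles, and much less is known. For strictly convex norms, Garibaldi \cite{Gar,GIS} adapted Sz\'ekely's method \cite{Sze} to obtain the exponent $3/4$, and $4/5$ under a hypothesis on bisectors. The exponent $6/7$ was proved for $\ell_p$ norms in \cite{AlQ}. Estimates for Falconer's problem give $4/5$ for well-distributed sets, both for smooth norms \cite{GIOW} and on Riemannian surfaces \cite{ILX}. Baire-generic norms have $(1-o(1))n$ distances \cite{ABS}, but this says nothing about a given norm.

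We obtain the exponent $1$ for every smooth metric, for sets of polynomial spread. The \emph{spread} of a finite set is the ratio between its largest and smallest nonzero distances. A Finsler metric is \emph{smooth} if it is $C^\infty$ away from the zero section and its unit circles have nonvanishing curvature. Every $C^\infty$ Riemannian metric is an example.

\begin{theorem}\label{th:main}
Let $K$ be a compact subset of a connected surface with a smooth Finsler metric. For every $\eps>0$ there is a constant $C$ such that every set of $n\ge2$ points in $K$ with spread $\Lambda$ determines at least
\[ C^{-1}n\Lambda^{-\eps} \]
distinct distances. These distances can be chosen so that any two differ by at least $\Lambda^{-C}$ times the smallest distance.
\end{theorem}

When $\Lambda=n^{O(1)}$ this gives $n^{1-o(1)}$ distances. Equally spaced points on a short geodesic determine $O(n)$ distances, so the exponent cannot be improved for any metric. No assumption is made on how the points are distributed. We have not been able to remove the dependence on $\Lambda$, and for sets of superpolynomial spread the problem remains open. Our proof gives no explicit value of $C$.

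For a norm we may rescale the set into a fixed compact set, which gives the following.

\begin{corollary}
Let $\|\cdot\|$ be a norm on $\RR^2$ whose unit circle is $C^\infty$ with nonvanishing curvature, and let $\eps>0$. Every set of $n$ points of $\{1,\ldots,N\}^2$ determines $\Omega(nN^{-\eps})$ distances in this norm. In particular, for $A\subset\{1,\ldots,N\}$,
\[ \big|\{\|(a_1-a_2,a_3-a_4)\|\colon a_1,a_2,a_3,a_4\in A\}\big|=\Omega(|A|^2N^{-\eps}). \]
\end{corollary}

\subsection{From distinct distances to tangencies}
Like Guth and Katz, we study quadruples with $d(p,q)=d(\bar p,\bar q)$, and regard each as a relation between $A=(p,\bar p)$ and $B=(q,\bar q)$. Locally we can write
\[ d(p,q)=\max_u\,(h(p,u)-h(q,u)), \]
where $u$ is the direction of the geodesic through $p$ and $q$. The relation then says that the graphs of $h(p,u)-h(\bar p,\bar u)$ and $h(q,u)-h(\bar q,\bar u)$ are tangent above a point $\bu=(u,\bar u)$. This is a higher-dimensional relative of Wolff's circle tangency problem \cite{Wol}. If there are $n^{1-\eps}$ distances, then a typical $A$ has $n^{1+\eps}$ tangencies. We show that this is impossible.

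\subsection{A protocol for tangent pairs}
Imagine that Alice holds $A$ and Bob holds $B$. They take turns revealing their points, a few digits at a time, in coordinates adapted to the tangency. The \emph{cost} of a message is the amount that it tells the listener. Its \emph{gain} is the amount by which it lowers the mutual information of $A$ and $B$. If the total gain is at least the cost incurred by either player, then there are $n^{1-o(1)}$ distances. We achieve this with three estimates.
\begin{itemize}[noitemsep]
\item Suppose that the listener's tangency points do not lie near a conic. If the speaker reveals nothing about position along the geodesics, then the gain is at least half the cost.
\item If instead the speaker's tangency points lie near a line, then the gain is at least the cost, with no such restriction.
\item When the first estimate is unavailable, two possible values of $A$ are themselves almost tangent. They form a symmetric instance of the problem, in which the first two estimates suffice.
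\end{itemize}

Several ideas come from elsewhere. Cost and gain are modelled on internal and external information in communication complexity \cite{BBCR}. Applying a Loomis--Whitney inequality one scale at a time follows Guth's proof of multilinear Kakeya \cite{Guth}. Fixing a radial coordinate once and reusing it at all scales is how Pramanik and Seeger \cite{PS} pass from the parabola to the cone. Passing from $(A,B)$ to two values of $A$ resembles Mattila's reduction \cite{Mat} in Falconer's problem, whose Euclidean case was recently settled in \cite{OA3}.

\subsection{Structure of the paper}
Section \ref{sec:prelim} collects our tools. Section \ref{sec:states} sets up the protocol, and Section \ref{sec:gain} proves the first two estimates. Section \ref{sec:sym} treats symmetric configurations, and Section \ref{sec:gen} reduces the general case to them. Theorem \ref{th:main} is proved in Section \ref{sec:proof}.

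\section{Preliminaries}\label{sec:prelim}

\subsection{Distances as critical values}
\begin{lemma}\label{le:h}
Every point of the surface lies in a coordinate disc $U$ with functions $h,k\colon U\times\RR/2\pi\mathbb Z\to\RR$, where $h$ is smooth, such that the following holds for all $p,q\in U$. Put $X=h(p,\cdot)-h(q,\cdot)$.
\begin{enumerate}[label=(\alph*),noitemsep]
\item $d(p,q)=\max X$.
\item For every $u$, each of $\|X\|_{C^3}$, $|X(u)|+|X'(u)|$ and $|X'(u)|+|X''(u)|$ is comparable to $|p-q|$.
\item If $p,q$ are within $\theta$ of $p_*$ and $u$ is within $\theta$ of $u_*$, then
$X''(u)=k(p_*,u_*)X(u)+O(|X'(u)|+\theta|p-q|)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $z(u)$ parametrize a small geodesic circle about the given point $o$, inside a geodesically convex neighborhood, and put $h(p,u)=d(p,z(u))$ for $p$ near $o$. The triangle inequality gives $X\le d(p,q)$. Equality holds where the geodesic from $p$ through $q$ meets the circle. This proves (a).

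The covector $\xi(u)=d_ph(o,u)$ is a regular parametrization of the negative of the dual unit circle at $o$. This curve has nonvanishing curvature and surrounds the origin, so $(\xi,\xi')$ and $(\xi',\xi'')$ are both bases. As $U$ shrinks, $X^{(j)}(u)=\xi^{(j)}(u)(p-q)+o(|p-q|)$, which proves (b). For (c), express $\partial_u^2d_ph$ in the basis $(d_ph,\partial_ud_ph)$ at $(p_*,u_*)$.
\end{proof}

\subsection{Coarse dimension}
To avoid repeated pigeonholing we use Hrushovski's coarse dimension \cite{Hru}; see \cite[Section 2.1]{BB} for a self-contained account. Fix numbers $N_i\to\infty$ and finite sets $P_i$, contained in a compact subset of $U$, with spread $O(N_i)$. Then $|P_i|=O(N_i^2)$.

We take an ultrapower of the structure of hereditarily finite sets over $\RR$, equipped with membership, the ordered field operations and $h$. Constants name $P=(P_i)$, $N=(N_i)$, and one more sequence chosen in Section \ref{sec:proof}. From now on numbers and finite sets belong to the ultrapower, except that exponents, dimensions and implied constants are standard. We write $x\asymp y$ if $|x/y|$ lies between two positive standard reals. Finite sets of tuples are ordered lexicographically, so their first elements are definable.

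A \emph{base} is a finite set $S$ of parameters, and juxtaposition denotes union. The dimension $\dim(a/S)$ is the infimum of the standard parts of $\log|Z|/\log N$, over $S$-definable finite sets $Z$ containing $a$. All elements below have finite dimension. We say that $\tilde a$ is a \emph{conjugate} of $a$ over $S$ if they satisfy the same formulas with parameters in $S$. Since cardinality is definable, the following standard facts hold.
\begin{itemize}[noitemsep]
\item Dimension is invariant under conjugation, and a conjugate of part of a tuple extends to a conjugate of the whole tuple.
\item $\dim(ab/S)=\dim(a/Sb)+\dim(b/S)$.
\item Given $a,b,S$, some conjugate $\tilde a$ of $a$ over $S$ has $\dim(\tilde a/Sb)=\dim(a/S)$. Every nonempty $S$-definable finite set contains an element whose dimension over $S$ is that of the set.
\end{itemize}
We write $a\lhd S$ if $\dim(a/S)=0$. Adding such an element to a base changes no dimensions. The mutual information
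\[ I(a;b/S)=\dim(a/S)-\dim(a/Sb) \]
is symmetric and nonnegative, and it obeys the chain rule. An \emph{independent copy} of $a$ over $S$ is a conjugate $\tilde a$ with $I(a;\tilde a/S)=0$. If $b_1,\ldots,b_k$ are independent over $Sa$, then
\begin{equation}\label{eq:sub}
I(a;b_1\cdots b_k/S)\le\textstyle\sum_i I(a;b_i/S).
\end{equation}

\parag{Scales.}
Let $v(x)$ be the standard part of $-\log|x|/\log N$. We write $\E(s)$ for any quantity with $v\ge s$, and $x\approx_s y$ if $x-y=\E(s)$. For rational $s$ and a point $x$ of $m$-space, the \emph{cell} $[x]_s$ is the nearest point of $N^{-s}\mathbb Z^m$. All levels of cells below are rational. Counting grid points shows that
\begin{equation}\label{eq:lip}
\dim([x]_t/y)\le m(t-s)\quad\text{if } x\approx_s y \text{ and } t\ge s.
\end{equation}
Consequently,
\begin{equation}\label{eq:copy}
[x]_s\lhd S\quad\text{if an independent copy $\tilde x$ over $S$ satisfies } \tilde x\approx_s x.
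\end{equation}

\subsection{Transversality}
The next lemma is a form of the Loomis--Whitney inequality.

\begin{lemma}\label{le:LW}
Let $\omega=\E(0)$ be a point of $m$-space, where $m\le4$, and let $\mu,\theta>0$. Suppose that $\omega$ satisfies $m$ affine equations up to errors $\E(\mu)$, whose coefficients are $\E(0)$ and whose determinant has $v\le\theta$. Suppose that the equations form $k$ groups, and the coefficients of the $i$-th group are $\lhd S_i$, where $S_i\supseteq S$. Then
\[ (k-1)\dim([\omega]_\mu/S)\ge\textstyle\sum_i\dim([\omega]_\mu/S_i)-O(\theta). \]
\end{lemma}
\begin{proof}
By \eqref{eq:lip} we may assume that $2\theta<\mu$. Let $C=[\omega]_\mu$, and let $F_i$ be the coefficients of the $i$-th group. Form $S'$ by adding to $S$ the cells $[F_i]_{2\theta}$, which have dimension $O(\theta)$. Choose conjugates $\tilde F_i$ of $F_i$ over $S'C$ that are independent over $S'C$. The new system still has a determinant with $v\le\theta$, and $C$ solves it up to $\E(\mu)$. Cramer's rule gives $\dim(C/S'\tilde F_1\cdots\tilde F_k)\le4\theta$. By \eqref{eq:sub},
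\[ \dim(C/S')-4\theta\le k\dim(C/S')-\textstyle\sum_i\dim(C/S'F_i). \]
Finally, $\dim(C/S'F_i)\ge\dim(C/S_i)-O(\theta)$.
\end{proof}

Let $V$ be the space of polynomials in $\bw=(w,\bar w)$ spanned by $1$, $w$, $\bar w$ and $Q(\bw)=w^2-\bar w^2$. It is invariant under translations. For four points $\bw_i$, let $D(\bw_1,\ldots,\bw_4)$ be the determinant of the functionals $g\mapsto g(\bw_i)$ on $V$.

\begin{lemma}\label{le:planes}
Let $\bw_1,\ldots,\bw_4=\E(0)$ and let $m_1,\ldots,m_4$ be unit vectors. For some $i\ne j$, the determinant $D_{ij}$ of the four functionals
\[ g(\bw_i),\quad \partial_{m_i}g(\bw_i),\quad g(\bw_j),\quad \partial_{m_j}g(\bw_j) \]
satisfies $v(D_{ij})\le M\,v(D(\bw_1,\ldots,\bw_4))$, where $M$ is an absolute constant.
\end{lemma}
\begin{proof}
First consider real points for which every $D_{ij}$ vanishes. The four two-dimensional spaces spanned by $g(\bw_i)$ and $\partial_{m_i}g(\bw_i)$ then meet pairwise. Hence they lie in a common three-dimensional space, or they contain a common nonzero functional. In the first case $D=0$. In the second case the functional annihilates all four polynomials $Q(\bw-\bw_i)$. The determinant of these polynomials is a nonzero constant times $D$, so again $D=0$.

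The \L ojasiewicz inequality \cite[Corollary 2.6.7]{BCR} now gives $|D|^M=O(\max|D_{ij}|)$ for points in the unit disc. The determinants are homogeneous, so rescaling proves the lemma.
\end{proof}

\parag{Thin and fat points.}
The letter $\delta$ always denotes a number $2^{-2^j}$ with $j$ large. Let $\bu$ be a point of the plane with $[\bu]_s\lhd S$. Choose $\mathbf c\lhd S$ with $\mathbf c\approx_s\bu$. We say that $\bu$ is \emph{$\delta$-thin at level $s$ over $S$} if some $g\in V$, with $g\lhd S$ and with coefficient vector satisfying $v=0$, has
\[ g\big(N^s(\bu-\mathbf c)\big)=\E(\delta). \]
Otherwise $\bu$ is \emph{$\delta$-fat}. This does not depend on $\mathbf c$, and it is unchanged if we add elements $\lhd S$ to the base. A $\delta$-fat point is $\delta'$-fat for every $\delta'\ge\delta$.

\begin{lemma}\label{le:fat}
(a) Suppose that $\bu$ is $\delta$-fat and $\mathbf c$ is definable over $S$. Then $\bu$ has four conjugates $\bu_i$ over $S$ for which the points $N^s(\bu_i-\mathbf c)$ satisfy $v(D)\le4\delta$. Every independent copy $\tilde\bu$ over $S$ has $v(\bu-\tilde\bu)<s+\delta$.

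(b) Suppose that $\bu$ is $\theta$-thin and $\theta/2\mu$ is an integer. For all but at most two of the integers $0\le j<\theta/2\mu$, the point $\bu$ is within $\E(s+(j+1)\mu)$ of a line that is $\lhd S[\bu]_{s+j\mu}$.
\end{lemma}
\begin{proof}
(a) If there are no such conjugates, then by saturation $\bu$ lies in an $S$-definable finite set all of whose quadruples have $|D|\le N^{-4\delta}$. Choose three of the corresponding functionals greedily, each as far as possible from the span of the earlier ones. A unit vector $g\in V$ that they annihilate is at most $N^{-\delta}$ on the whole set, and can be chosen definably. Thus $\bu$ is thin. If $v(\bu-\tilde\bu)\ge s+\delta$, then $[\bu]_{s+\delta}\lhd S$ by \eqref{eq:copy}, and a linear $g$ shows that $\bu$ is thin.

(b) Put $\bw=N^s(\bu-\mathbf c)$, $\gamma=v(\nabla g(\bw))$ and $t=j\mu$. If $\gamma\le t-\mu$, expand $g$ about the point corresponding to $[\bu]_{s+t}$. The quadratic term is $\E(2t)$, and $2t\le\theta$. So $\bw$ is within $\E(2t-\gamma)=\E(t+\mu)$ of the zero set of the affine part. If $\gamma\ge t+\mu$, then the quadratic coefficient of $g$ has $v=0$. So $\bw$ is within $\E(\gamma)$ of the critical point of $g$, which is $\lhd S$. At most two values of $j$ satisfy $|\gamma-t|<\mu$.
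\end{proof}

\section{Configurations and states}\label{sec:states}
Fix a small rational $L>0$. Given a scale $\lambda$, put $\gamma_p=h(p,\cdot)/\lambda$. A \emph{configuration of precision $T$} consists of $A=(p,\bar p)$ and $B=(q,\bar q)$ in $P^2$, together with $\lambda,p_*,q_*,u_*$, such that
\begin{itemize}[noitemsep]
\item $|p-q|\asymp|\bar p-\bar q|\asymp\lambda$, \ $p,\bar p\approx_Lp_*$, \ and \ $q,\bar q\approx_Lq_*$;
\item $\gamma_p-\gamma_q$ and $\gamma_{\bar p}-\gamma_{\bar q}$ have critical points $u,\bar u\approx_Lu_*$;
\item the two critical values differ by $\E(2T)$.
\end{itemize}
Unless we say otherwise, bases contain $\lambda,p_*,q_*,u_*$. We write $\bu=(u,\bar u)$, \ $\|A-A_1\|=|A-A_1|/\lambda$, and $[A]_s$ for $[A/\lambda]_s$.

By Lemma \ref{le:h}(b) these critical points are uniformly nondegenerate. If $\|A-A_1\|$ and $\|B-B_1\|$ are infinitesimal, we can therefore define $\bu(A_1,B_1)$ as the corresponding pair of nearby critical points, and $\Psi(A_1,B_1)$ as the difference of the critical values. Thus $\Psi(A,B)=\E(2T)$.

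\subsection{Perturbing a critical value}
The following lemma is applied separately to the unbarred and the barred points.

\begin{lemma}\label{le:geom}
Suppose that $|p_0-q_0|\asymp\lambda$ and that $F=\gamma_{p_0}-\gamma_{q_0}$ has a critical point $u_0$. Let $X=\gamma_{p_1}-\gamma_{p_0}$ and $Y=\gamma_{q_0}-\gamma_{q_1}$ have infinitesimal $C^3$ norms, which are $\E(\alpha)$ and $\E(\beta)$ respectively. Suppose that $X'(u_0)=\E(a)$ and $Y'(u_0)=\E(b)$, where
\begin{equation}\label{eq:levels}
a,b\ge L,\qquad \alpha\ge\max(0,a-b),\qquad \beta\ge\max(0,b-a).
\end{equation}
For $s,t\in[0,1]$, let $u_{st}$ be the critical point of $F+sX+tY$ near $u_0$. Let $D_{st}$ be the critical value and $-\ell_{st}$ the second derivative there. Put $\Box=D_{11}-D_{01}-D_{10}+D_{00}$ and $\eta=u_{01}-u_{00}$.

(a) We have $u_{1t}\approx_au_{0t}$, \ $u_{s1}\approx_bu_{s0}$, \ $\Box=\E(a+b)$, and $D_{10}-D_{00}=X(u_0)+\E(2a)$.

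(b) If $0<\mu\le\min(L,\alpha,\beta+a-b)$, then
\begin{align*}
u_{11}-u_{10}&=\eta+\E(b+\mu),\\
u_{10}-u_{00}&=X'(u_0)/\ell_{00}+\E(a+\mu),\\
u_{11}-u_{01}&=\big(X'(u_0)+X''(u_0)\eta\big)/\ell_{01}+\E(a+\mu),\\
\Box&=X'(u_0)\eta+\tfrac12X''(u_0)\eta^2+\E(a+b+\mu).
\end{align*}
\end{lemma}
\begin{proof}
We have $\ell_{st}\asymp1$, and every $u_{st}$ is within $\E(\min(a,b))$ of $u_0$. At such points $X'=\E(a)$ and $Y'=\E(b)$, by \eqref{eq:levels}. Part (a) now follows from
\[ \partial_su_{st}=\frac{X'(u_{st})}{\ell_{st}},\qquad \partial_tu_{st}=\frac{Y'(u_{st})}{\ell_{st}},\qquad \partial_sD_{st}=X(u_{st}). \]
For (b), vary $s$ with $t$ fixed. Then $\ell_{st}$ changes by $\E(\mu)$, \ $X'(u_{st})$ by $\E(a+\alpha)$, and $Y'(u_{st})$ by $\E(a+\beta)$. So $\partial_su$ is independent of $s$ up to $\E(a+\mu)$, and $\partial_tu$ up to $\E(b+\mu)$. This gives the first three formulas, and shows that $u_{s1}-u_{s0}=\eta+\E(b+\mu)$ for every $s$. The last formula follows by Taylor expansion in $\Box=\int_0^1(X(u_{s1})-X(u_{s0}))\,ds$.
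\end{proof}

Note that the hypothesis $X'(u_0)=\E(a)$ is equivalent to $u_{10}\approx_au_{00}$.

\subsection{States}
A \emph{state} is a base $S$ with marked elements $A_0,B_0\in P^2$, \emph{levels} $a,b$ and \emph{depths} $\alpha,\beta$ satisfying \eqref{eq:levels}. We require that $\|A-A_0\|$ and $\|B-B_0\|$ be infinitesimal, that they be $\E(\alpha)$ and $\E(\beta)$ respectively, and that
\[ \bu(A,B_0)\approx_a\bu(A_0,B_0)\approx_b\bu(A_0,B). \]
By Lemma \ref{le:geom}(a), $\bu\approx_a\bu(A_0,B)$ and $\bu\approx_b\bu(A,B_0)$. Hence $[\bu]_a\lhd SB$ and $[\bu]_b\lhd SA$. We call \emph{Alice} thin or fat according as $\bu$ is thin or fat at level $a$ over $SB$. For \emph{Bob} we use level $b$ over $SA$. Everything we say about one player also applies to the other.

\parag{Diagonal states.}
Let $s\ge L$. For the pair $(p,q)$, let $Z_s$ consist of $\lambda$, the cell $c=[u]_s$, the cell $[\gamma_p'(c)]_s$, and the points nearest to $p/\lambda$ and $q/\lambda$ in the grid of mesh $1/\lceil\log_2N\rceil$. Since $\gamma_p'(c)\approx_s\gamma_q'(c)$, we have
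\begin{equation}\label{eq:tube}
Z_s\lhd(\lambda,p,[u]_s)\quad\text{and}\quad Z_s\lhd(\lambda,q,[u]_s).
\end{equation}
Let $(p_0,q_0)$ be the first pair of $P^2$ with the same data $Z_s$. Do the same for the barred points. Adding all of this to a base produces a state with $a=b=s$ and $\alpha=\beta=0$, which we call the \emph{diagonal state} at level $s$.

\parag{Announcements.}
Let $a'\ge a$ and $\alpha'\ge\max(\alpha,a'-b)$, with $\alpha'>0$ and $a'+b\le2T$. Alice \emph{announces} $(a',\alpha')$ by adding to $S$ the message
\[ W=\big([\Psi(A,B_0)]_{a'+b},\ [\bu(A,B_0)]_{a'},\ [A]_{\alpha'}\big), \]
together with the first element $A_0'$ of $P^2$ that gives the same message. Call the new base $S'$. The \emph{cost} of the announcement is $\dim(W/SB)$, and its \emph{gain} is $\dim(W/S)-\dim(W/SB)\ge0$.

Since $W$ is definable over $SA$, the announcement lowers $\dim(A/SB)$ by its cost and lowers $I(A;B/S)$ by its gain. It does not change $\dim(B/SA)$, or whether Bob is fat.

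\begin{lemma}\label{le:cost}
The base $S'$, marked by $A_0'$ and $B_0$, is a state with levels $a',b$ and depths $\alpha',\beta$. Over $SB$, each of $W$ and $([\bu]_{a'},[A]_{\alpha'})$ has dimension zero given the other. In particular the cost is at most $2(a'-a)+4(\alpha'-\alpha)$.
\end{lemma}
\begin{proof}
The point $A_0'$ satisfies the conditions imposed on $A$ by the old state. Lemma \ref{le:geom}(a) thus gives $\bu(A_0',B)\approx_b\bu(A_0',B_0)$. The other conditions for a state are immediate, and they imply $[\bu]_{a'}\lhd S'B$.

Conversely, let $\tilde A$ be an independent copy of $A$ over $SB[\bu]_{a'}[A]_{\alpha'}$. Apply Lemma \ref{le:geom}(a) with $(\tilde A,B)$ as the pair of index $0$ and $(A,B_0)$ as the pair of index $1$, using the parameters $a',b,\alpha',\beta$. It gives $\bu(A,B_0)\approx_{a'}\bu(\tilde A,B_0)$ and
\[ \Psi(A,B_0)-\Psi(\tilde A,B_0)=\Psi(A,B)-\Psi(\tilde A,B)+\E(a'+b)=\E(a'+b). \]
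Now use \eqref{eq:copy}. The bound on the cost follows from \eqref{eq:lip}.
\end{proof}

\section{The gain from one turn}\label{sec:gain}
In this section Bob is $\delta$-fat, and we put
\[ \mu=\delta^{1/2},\qquad\theta=\delta^{1/4}. \]
A \emph{step} is the announcement $(a+\mu,\max(\alpha,a+\mu-b))$ by Alice.

\begin{lemma}\label{le:step}
Suppose that the current state results from an announcement by Alice, that $\mu\le\min(L,\alpha,\beta+a-b)$, and that $a+b+\mu\le2T$. Let $x$ be the cost of the next step.

(a) If $\alpha\ge a+\mu-b$, then its gain is at least $x/2-O(\delta)$.

(b) If $\bu$ is within $\E(a+\mu)$ of a line that is $\lhd SB$, then its gain is at least $x-O(\delta)$.
\end{lemma}
\begin{proof}
Put $X=\gamma_p-\gamma_{p_0}$, \ $\bar X=\gamma_{\bar p}-\gamma_{\bar p_0}$, and $(u_0,\bar u_0)=\bu(A_0,B_0)$. Since Alice spoke last,
\[ \zeta:=\Psi(A,B_0)-\Psi(A_0,B_0)=\E(a+b). \]
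Lemma \ref{le:geom}(a) then gives $X(u_0)\approx_a\bar X(\bar u_0)$. By Lemma \ref{le:h}(c),
\begin{equation}\label{eq:tie}
X''(u_0)-\bar X''(\bar u_0)=\E(\min(a,\alpha+\mu))=\E(a-b+\mu).
\end{equation}
Define
\[ \omega=\big(N^{a+b}\zeta,\ N^aX'(u_0),\ N^a\bar X'(\bar u_0),\ N^{a-b}X''(u_0)\big)=\E(0). \]

Over $S$, each of $[\omega]_\mu$ and the message $W$ of the step has dimension zero given the other. For the first three coordinates this follows from the second formula of Lemma \ref{le:geom}(b). The cell of $A$ in $W$ determines the last coordinate up to $\E(\mu)$. Conversely, if the depth increases, then the new depth is $a+\mu-b\le a$. By Lemma \ref{le:h}(b) and \eqref{eq:tie}, $[\omega]_\mu$ determines $A$ to this depth.

\parag{The equations supplied by Bob.}
Write $\omega=(\omega_0,\ldots,\omega_3)$ and set
\[ g_\omega(w,\bar w)=\omega_0+\omega_1w-\omega_2\bar w+\tfrac12\omega_3(w^2-\bar w^2)\in V. \]
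Let $\bw=N^b(\bu(A_0,B)-\bu(A_0,B_0))$, which is definable over $SB$. Since $\Psi(A,B)=\E(2T)$, Lemma \ref{le:geom}(b) and \eqref{eq:tie} give
\begin{align}
g_\omega(\bw)&=-N^{a+b}\Psi(A_0,B)+\E(\mu),\label{eq:value}\\
N^a(\bu-\bu(A_0,B))&=\big(\partial_wg_\omega(\bw)/\ell,\ -\partial_{\bar w}g_\omega(\bw)/\bar\ell\,\big)+\E(\mu).\label{eq:grad}
\end{align}
Here $\ell,\bar\ell\asymp1$ are definable over $SB$.

The first formula of Lemma \ref{le:geom}(b) shows that $\bw\approx_\mu N^b(\bu-\bu(A,B_0))$. Bob is fat and $4\delta<\mu$. So Lemma \ref{le:fat}(a) provides conjugates $B_1,\ldots,B_4$ of $B$ over $SA$ whose points $\bw_i$ satisfy $v(D)\le4\delta$. Each satisfies \eqref{eq:value} and \eqref{eq:grad}, and $\dim(W/SB_i)=x$.

\parag{Part (a).}
Here $\omega_3=\E(\mu)$, so we may discard this coordinate. Expanding $D$ along the column of $Q$ shows that three of the equations \eqref{eq:value} have a determinant with $v\le4\delta$ in the variables $\omega_0,\omega_1,\omega_2$. Lemma \ref{le:LW} gives $2\dim(W/S)\ge3x-O(\delta)$.

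\parag{Part (b).}
By conjugation, each $B_i$ has a line as in the hypothesis. By \eqref{eq:grad}, this line prescribes a directional derivative of $g_\omega$ at $\bw_i$ up to $\E(\mu)$. Together with \eqref{eq:value}, we obtain two equations with coefficients $\lhd SB_i$. By Lemma \ref{le:planes}, two of these four systems together have a determinant with $v\le4M\delta$. Lemma \ref{le:LW} gives $\dim(W/S)\ge2x-O(\delta)$.
\end{proof}

\parag{Turns.}
Fix a minimum depth $\kappa\in[\theta,L]$. A \emph{turn} of Alice opens with the announcement $(a+\mu,\max(\alpha,\kappa,a+\mu-b))$. This costs $O(\kappa)$ in her first turn and $O(\mu)$ in later turns. From then on the hypotheses of Lemma \ref{le:step} hold, as long as the levels remain below $T$. The turn continues with moves of two kinds.
\begin{itemize}
\item A \emph{frozen move} is possible when $[A]_{a+\mu-b}\lhd S$, which is automatic if $a+\mu-b\le\alpha$. If necessary, Alice raises her depth to $a+\mu-b$ at no cost. She then makes one step. By Lemma \ref{le:step}(a), the gain is at least half the cost, up to an error $O(\delta)$.
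\item A \emph{thin move} is possible when Alice is $\theta$-thin. She makes $\theta/2\mu$ steps. By Lemma \ref{le:fat}(b), Lemma \ref{le:step}(b) applies to all but two of them. So the gain is at least the cost, up to an error $O(\mu)$.
\end{itemize}

A frozen move raises the level by $\mu$, and a thin move raises it by $\theta/2$. So in a turn that raises the level by $l$, the errors and the cost of the opening add up to $O(\theta(1+l))$, apart from the initial $O(\kappa)$. Every completed turn will end with the speaker $\theta$-fat. The other player can then take a turn, with $\delta^{1/4}$ in place of $\delta$.

In our protocols, the number of turns and the total rise in level are bounded independently of $\delta$. We can therefore make the sum of these errors as small as we like by choosing the initial $\delta$ small. We call such errors \emph{negligible}.

\section{Symmetric configurations}\label{sec:sym}
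\begin{proposition}\label{pr:sym}
For every $\eta>0$ there is $\delta=\delta(\eta,L)>0$ with the following property. Consider a configuration of precision $T$, and a state $S$ with both levels equal to $s_0\in[T-1,T]$ and both depths zero. Suppose that Bob is $\delta$-fat and that
\[ \phi(s):=\dim([\bu]_s/SA)=\dim([\bu]_s/SB)\qquad(s_0\le s\le T). \]
Then $I(A;B/S)\ge\phi(T)-\eta$.
\end{proposition}
\begin{proof}
Choose a minimum depth $\kappa\le L$ that is small compared to $\eta$. The players alternate turns, starting with Alice. In each turn the speaker makes frozen moves until the speaker's level exceeds the listener's by at least $\kappa/2$. The depth is at least $\kappa$, so these moves are possible and leave the depth unchanged. The speaker then makes thin moves until becoming fat. We stop as soon as a level reaches $T-\kappa$. There are $O(1/\kappa)$ turns.

By Lemma \ref{le:cost}, a frozen move from level $s$ costs at most $\phi(s+\mu)-\phi(s)$. Up to the error, its gain is therefore at least its cost minus $\frac12(\phi(s+\mu)-\phi(s))$. The same lemma shows that a player who has reached level $s$ has incurred a total cost of at least $\phi(s)$.

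Let $s$ be the listener's level when we stop. Every frozen move of either player ended at a level at most $s_1=\min(s+\kappa,T)$. The total gain is thus at least
\[ \phi(s)+\phi(T-\kappa)-2\cdot\tfrac12\phi(s_1)-O(\kappa)\ge\phi(T)-O(\kappa), \]
because $\phi$ is $2$-Lipschitz by \eqref{eq:lip}. The total gain is at most $I(A;B/S)$.
\end{proof}

\section{General configurations}\label{sec:gen}
In general the two players incur their costs at different levels. To keep the costs balanced, one player may have to move far ahead of the other, and frozen moves may then be impossible. The next lemma shows that in this event we have already gained enough.

\subsection{When a frozen move is impossible}
\begin{lemma}\label{le:swap}
For every $\eta>0$ there is $\delta_0=\delta_0(\eta,L)>0$ with the following property. Let $S$ be a state with $b\le a$ and depths at least $L$, in which Bob is $\delta_0$-fat. Suppose that Bob raises his level to $b_1\in[b+2\delta_0,b+1]$ without changing his depth, at total cost $y$. Suppose that Alice then makes one or more announcements, at total cost $x$, reaching a state $S'$ with level $a_1$. If
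\[ \dim([A]_{a_1+\mu-b_1}/S')>0 \]
for some $0<\mu\le\delta_0$, then the total gain from $S$ to $S'$ is at least $2y-x-\eta$.
\end{lemma}
\begin{proof}
We take $\delta_0<L$. Since Alice's depth is at least $L$, the hypothesis forces $a_1>b_1$. Let $\tilde A$ be an independent copy of $A$ over $S'$, and put $T_1=b_1-\mu$.

\parag{A new configuration.}
Let $X$ and $\bar X$ be the differences of the functions $\gamma$ attached to the corresponding points of $A$ and $\tilde A$. Let $(u_0,\bar u_0)$ be the value of $\bu$ at the marked points of $S'$. Since Alice spoke last, Lemma \ref{le:geom}(a) gives
\[ X'(u_0),\bar X'(\bar u_0)=\E(a_1),\qquad X(u_0)-\bar X(\bar u_0)=\E(a_1+b_1). \]
By \eqref{eq:copy}, $\rho=v(\|A-\tilde A\|)$ is at most $a_1-T_1$. Lemma \ref{le:h}(b) now shows that $X(u_0)$, $X''(u_0)$, $\|X\|_{C^3}$ and their barred versions are all $\asymp\|A-\tilde A\|$.

Hence $X$ has a critical point within $\E(a_1-\rho)$ of $u_0$, with critical value $X(u_0)+\E(2a_1-\rho)$, and likewise for $\bar X$. After division by $\|A-\tilde A\|$, the two critical values differ by $\E(2T_1)$. So $(A,\tilde A)$ is a configuration of precision $T_1$, with $q_*$ replaced by $p_*$. As its scale we take $\lambda$ times a power of $2$, which has dimension zero over $S$. Its tangency point is $\approx_{T_1}\bu$.

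\parag{Symmetry.}
For $s\le T_1$, put $\phi(s)=\dim([\bu]_s/SA)$. The point $(u_0,\bar u_0)\approx_{b_1}\bu$ is definable over $S'$, and $A,\tilde A$ are conjugate over $S'$. Thus $\dim([\bu]_s/S\tilde A)=\phi(s)$ as well.

Extend $S$ to the diagonal state at level $b$ for the new configuration. Since $[\bu]_b\lhd S$, \eqref{eq:tube} shows that the added elements are $\lhd SA$ and $\lhd S\tilde A$. Adding them changes neither $\phi$ nor fatness, and it does not increase the mutual information. The second player is $\delta_0$-fat because Bob was and $T_1\ge b+\delta_0$. For small $\delta_0$, Proposition \ref{pr:sym} gives
\begin{equation}\label{eq:symgain}
I(A;\tilde A/S)\ge\phi(T_1)-\eta/2.
\end{equation}

\parag{The gain.}
By independence and the chain rule,
\[ I(A;S'/S)=I(A;\tilde A/S)+I(A;S'/S\tilde A). \]
The last term is at least $\phi(T_1)$, because $[\bu]_{T_1}\lhd S'$ and $[\bu]_{T_1}\lhd SA\tilde A$. The total gain is
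\[ I(A;B/S)-I(A;B/S')=I(A;S'/S)-I(A;S'/SB)=I(A;S'/S)-x. \]
Finally, $y=\dim([\bu]_{b_1}/SA)$ by Lemma \ref{le:cost}, so $\phi(T_1)\ge y-2\mu$. Combining these facts with \eqref{eq:symgain} proves the lemma.
\end{proof}

\subsection{Running the protocol}
For the rest of this section, the configuration has precision $T$ for every $T$. The function $\dim([\bu]_s/A)+\dim([\bu]_s/B)$ is nondecreasing and at most $8$. We can therefore fix an integer $T_0$, with $3\le T_0=O(1/L)$, such that
\begin{equation}\label{eq:gap}
\dim([\bu]_{T_0+3}/[\bu]_{T_0}A)\le L,\qquad\dim([\bu]_{T_0+3}/[\bu]_{T_0}B)\le L.
\end{equation}

The bound on the spread shows that two points of $P$ at distance $\lambda\cdot\E(2)$ are equal. By Lemma \ref{le:h}(b), it follows that
\begin{equation}\label{eq:other}
\text{each of $p,\bar p$ is determined by the other, together with $B$ and $[\bu]_2$.}
\end{equation}
Indeed, these data determine the value and the derivative of its function at the tangency point, up to $\E(2)$.

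For a base $S$, define
\[ \Phi(S)=\max\big\{\dim(A/S)-2\dim(A/SB),\ \dim(B/S)-2\dim(B/SA)\big\}. \]
The two terms equal $I(A;B/S)-\dim(A/SB)$ and $I(A;B/S)-\dim(B/SA)$. Suppose that announcements leading from $S$ to $S'$ have total gain $G$, and cost $x$ for Alice and $y$ for Bob. Then
\begin{equation}\label{eq:pot}
\Phi(S')\le\Phi(S)+\max(x,y)-G.
\end{equation}

\begin{lemma}\label{le:end}
If $a\ge T_0>b$ and Bob is $\delta$-fat, then $\Phi(S)\ge-2L$.
\end{lemma}
\begin{proof}
Let $B^*$ be an independent copy of $B$ over $SA$, with tangency point $\bu^*$. By Lemma \ref{le:fat}(a), $v(\bu-\bu^*)\le T_0+1$. We may assume that this holds for the unbarred coordinates.

Consider a conjugate of $A$ over $SBB^*[\bu]_{T_0+3}[\bu^*]_{T_0+3}$, and let $X$ be the difference between $\gamma_p$ and the corresponding function of the conjugate. Then $X'(u)$ and $X'(u^*)$ are $\E(T_0+3)$. At some intermediate point, both $X'$ and $X''$ are therefore $\E(2)$. By Lemma \ref{le:h}(b) the conjugate has the same point $p$, and by \eqref{eq:other} it equals $A$.

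Using \eqref{eq:gap}, we get $\dim(A/SBB^*)\le2L$. Now \eqref{eq:sub} gives
\[ \dim(A/S)-2L\le2\dim(A/S)-2\dim(A/SB).\qedhere \]
\end{proof}

\begin{proposition}\label{pr:main}
There is $\delta=\delta(L)>0$ such that $\Phi(S)\ge-O(L)$ for every diagonal state $S$ at a level below $T_0$ in which at least one player is $\delta$-fat. The implied constant is absolute.
\end{proposition}
\begin{proof}
We use the minimum depth $L$, and we stop as soon as a level reaches $T_0$, even in the middle of a turn. The listener is then fat, so Lemma \ref{le:end} applies. It suffices to show that $\Phi$ increases by $O(L)$ in total. We omit negligible errors.

Say that Bob is fat. Alice opens a turn and makes thin moves until she is fat. Then Bob does the same. By \eqref{eq:pot}, this increases $\Phi$ by $O(L)$. Both players are now fat and have depth at least $L$. We proceed in rounds, each of which preserves these properties.

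\parag{A round.}
By symmetry, assume that $b\le a$ at the start of the round. Bob makes frozen moves until his level is at least $b+L^3$. He then makes thin moves until he is fat, at a level $b_1$. Let $y$ be the cost of this turn.

If $b_1>b+L/2$, we call the round \emph{long} and end it. The gain is at least $y-O(L^3)$, so $\Phi$ increases by $O(L^3)$.

Otherwise Bob's depth has not changed, and his gain is at least $y/2$. Alice now takes a turn. Whenever she is thin, she makes a thin move. Whenever she is fat, she makes a frozen move if it is possible and her cost in this turn is still below $y$. If either condition fails, the round ends.

Let $x$ be her cost and $G$ the total gain of the round. Her frozen moves cost at most $y$ in all, so
\[ G\ge y/2+(x-y/2)=x. \]
If $x\ge y$, then $\Phi$ does not increase. If $x<y$, then she stopped because a frozen move was impossible. Lemma \ref{le:swap} with $\eta=L^5$ gives $G\ge2y-x-L^5\ge y-L^5$, so $\Phi$ increases by at most $L^5$.

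\parag{Adding up.}
Every round raises $a+b$ by at least $L^3$, and $T_0=O(1/L)$. So there are $O(L^{-4})$ rounds, of which $O(L^{-2})$ are long. We choose $\delta$ so small that all fatness parameters and step lengths that occur are below the $\delta_0$ of Lemma \ref{le:swap}, which we may take to be at most $L^3/2$. The completed rounds increase $\Phi$ by
\[ O(L^{-2}\cdot L^3+L^{-4}\cdot L^5)=O(L). \]
In the interrupted round the frozen moves cost $O(L)$, so it also contributes $O(L)$.
\end{proof}

\section{The distinct distances problem}\label{sec:proof}
It remains to reach a state in which some player is fat. This is the only place where we use the fact that $A$ and $B$ range over a Cartesian product.

\begin{proof}[Proof of Theorem \ref{th:main}]
Suppose that the theorem fails for some $\eps>0$. For each $i$, take a counterexample with $C=i$, having $n_i$ points, spread $N_i$ and smallest distance $m_i$. Then $n_i\to\infty$, and hence $N_i\to\infty$. Cover $K$ by finitely many compact sets, each inside a disc from Lemma \ref{le:h}. After passing to a subsequence, one of them contains a subset $P_i$ of $\Omega(n_i)$ points of the $i$-th counterexample.

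Form the ultrapower of Section \ref{sec:prelim}, with a constant for the sequence $m_iN_i^{-i}$. Let $\nu$ be the dimension of $P$, so that $\eps\le\nu\le2$. Choose $(p,q)\in P^2$ with $\dim(pq)=2\nu$. Let $f$ be $d(p,q)$ rounded to a multiple of the new constant. By assumption,
\begin{equation}\label{eq:few}
\dim(f)\le\nu-\eps.
\end{equation}

\parag{The configuration.}
Let $\lambda$ be the power of $2$ nearest to $|p-q|$. It has dimension zero, since there are $O(\log N)$ possibilities. Let $u$ be the point where $\gamma_p-\gamma_q$ attains its maximum. Put $p_*=[p]_L$, $q_*=[q]_L$, $u_*=[u]_L$, and $S_0=\{\lambda,p_*,q_*,u_*\}$. Then $\dim(S_0)\le5L$. In this section a dimension with no base indicated is taken over the empty set.

Let $(\bar p,\bar q)$ be an independent copy of $(p,q)$ over $S_0f$. Then $A=(p,\bar p)$ and $B=(q,\bar q)$ form a configuration of every precision. We have $\dim(AB)=4\nu-\dim(S_0f)$ and $\dim(A),\dim(B)\le2\nu$. By \eqref{eq:few},
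\begin{equation}\label{eq:degree}
\dim(A/S_0B),\ \dim(B/S_0A)\ \ge\ \nu+\eps-O(L).
\end{equation}

Fix $T_0$ as in \eqref{eq:gap}, and $\delta\le L^2$ as in Proposition \ref{pr:main}. Let $S_s$ be the diagonal state at level $s$ over $S_0$. Among the levels $L+j\delta/2$, let $s$ be the first at which either $s\ge T_0$ or some player is $\delta$-fat in $S_s$. Put
\[ \sigma(t)=\dim([u]_t/q)=\dim([\bar u]_t/\bar q). \]

\parag{The levels before $s$.}
Alice is thin at all the earlier levels in our list. Divide $[L,s]$ into intervals $[t,t+\delta^2]$. By Lemma \ref{le:fat}(b) and \eqref{eq:tube}, for all but an $O(\delta)$ fraction of these intervals, $\bu$ is within $\E(t+\delta^2)$ of a line that is $\lhd S_0B[\bu]_t$. Such a line is a graph of slope at most $1$ in absolute value over one of the two axes. Hence
\[ \dim([\bu]_{t+\delta^2}/S_0B[\bu]_t)\le\sigma(t+\delta^2)-\sigma(t). \]
The exceptional intervals have total length $O(\delta T_0)=O(L)$. Summing gives
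\begin{equation}\label{eq:top}
\dim([\bu]_s/S_0B)\le\sigma(s)+O(L).
\end{equation}

If $s\ge T_0$, then \eqref{eq:other} and \eqref{eq:top} give
\[ \dim(A/S_0B)\le\sigma(s)+O(L)+\dim(p/q[u]_s)=\nu+O(L). \]
For small $L$ this contradicts \eqref{eq:degree}. So $s<T_0$, and some player is fat in $S_s$.

\parag{The product structure.}
We claim that $\dim(p/Z_s)\le\nu-\sigma(s)$. Let $\tilde q$ be a conjugate of $q$ over $Z_s$ that is independent of $p$ over $Z_s$. The function $\gamma_p-\gamma_{\tilde q}$ has boundedly many critical points, and one of them is $\approx_su$. By \eqref{eq:tube}, $Z_s\lhd p\tilde q$. Therefore
\begin{align*}
\dim(Z_s)+\dim(q/Z_s)+\dim(p/Z_s)&=\dim(p\tilde q)\le2\nu\\
&=\dim(Z_s)+\dim(q/Z_s)+\dim(p/qZ_s).
\end{align*}
Since $\dim(p/qZ_s)=\nu-\sigma(s)$, the claim follows. It also holds for the barred points, so
\[ \dim(A/S_s)\le2\nu-2\sigma(s). \]

On the other hand, \eqref{eq:tube}, \eqref{eq:degree} and \eqref{eq:top} give
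\[ \dim(A/S_sB)\ge\nu+\eps-\sigma(s)-O(L). \]
Thus $\dim(A/S_s)-2\dim(A/S_sB)\le-2\eps+O(L)$. Bob is also thin at all the earlier levels, so the same argument applies to him. We conclude that $\Phi(S_s)\le-2\eps+O(L)$. When $L$ is small compared to $\eps$, this contradicts Proposition \ref{pr:main}.
\end{proof}

\end{document}
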